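# Weak–strong uniqueness and the inviscid limit for SQG and generalized SQG patches

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the generalized SQG equation with parameter $0<\beta<2$, where $\beta=1$ is SQG. We prove that a patch solution with $C^{1+\beta}$ boundary is unique and stable among all weak solutions with values in $[0,1]$. For SQG this means an embedded boundary of bounded curvature. The competing solution need not be a patch and needs no regularity. It follows that almost-sharp fronts and viscous solutions converge to the contour dynamics solution for as long as the contour stays regular. For initial thickness $\delta$ and viscosity $\nu$, the $L^1$ error is $O(\delta+\sqrt{\nu t})$.

## 1. Introduction

We study, on $\mathbb R^2$,
$$
\partial_t\theta+v\cdot\nabla\theta+\nu\Lambda^\gamma\theta=0,\qquad v=K*\theta,\qquad K(z)=c_\beta\frac{z^\perp}{|z|^{2+\beta}}. \tag{1}
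$$
Here $0<\beta<2$, $c_\beta\neq0$, $\nu\ge0$, $0<\gamma\le2$ and $\Lambda=(-\Delta)^{1/2}$. A *patch* is a solution $\chi_{\Omega_t}$ with $\nu=0$.

For the Euler equation ($\beta=0$), Yudovich's theorem shows that a patch is the only weak solution in $L^1\cap L^\infty$ with its datum. The inviscid limit of Euler patches is also well understood [CW, AD]. For $\beta>0$ the velocity of a patch is not log-Lipschitz, and for $\beta\ge1$ it is unbounded. This leaves a basic question.

> Does contour dynamics describe the PDE? Or can weak solutions, smoothed fronts or slightly viscous solutions leave the patch solution while its boundary is still smooth?

### 1.1. Previous results

**Uniqueness** is known when *both* solutions are regular patches. The main results are as follows.

| Range | Regularity of both boundaries | Reference |
|---|---|---|
| $\beta<1$ | $H^3$ | Kiselev–Yao–Zlatoš [KYZ] |
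| $\beta=1$ | $C^{2,s}$, $s>0$ | Córdoba–Córdoba–Gancedo [CCG] |
| $1<\beta<2$ | $H^3$ | Gancedo–Patel [GP] |
| $\beta<1$ | $W^{2,p}$, $p>1/(1-\beta)$ | Luo [L] |
| $\beta<1/2$ | $C^{1,s}$, $s>2\beta$ | Luo [L] |
| $\beta\le1$ | $H^2$ | Chen–Sun [CS] |

Ambrose, Hadadifard and Kelliher [AHK] stress that uniqueness among weak solutions is not known. In [L] it is remarked that patches are not expected to be unique among bounded weak solutions. In rougher classes, weak solutions of SQG are non-unique [BSV, BJN].

**Almost-sharp fronts** are solutions that pass from $0$ to $1$ across a layer of width $\delta$. The papers [CFR, FLR, KR] show that *if* a solution keeps this structure, then the layer satisfies the contour equation up to a small error. Fefferman and Rodrigo [FR] constructed special analytic families for SQG whose lifespan is independent of $\delta$.

**The inviscid limit** for rough data is known to produce some weak solution along a subsequence; see [DY] and its references. To my knowledge, this limit has not been identified with the patch solution for general smooth patch data, for any $\beta>0$.

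### 1.2. Definitions

Set
$$
\mathcal B_\psi(f,g)=\frac12\iint K(x-y)\cdot\big(\nabla\psi(x)-\nabla\psi(y)\big)f(x)g(y)\,dx\,dy .
$$
This form is symmetric. Since $\beta<2$, it satisfies $|\mathcal B_\psi(f,g)|\lesssim\|\nabla^2\psi\|_\infty\|f\|_{L^1}\|g\|_{L^1\cap L^\infty}$.

Let $\mathcal T$ be the class of functions $\psi(x,t)$ that equal a constant for large $|x|$ and have $\nabla^k\psi$ and $\nabla^k\partial_t\psi$ continuous for all $k$. A *weak solution* is a bounded map $\theta:[0,T]\to L^1\cap L^\infty$, weak-$*$ continuous into $L^\infty$, such that
$$
\Big[\int\theta\psi\Big]_0^t=\int_0^t\Big(\int\theta\,(\partial_t\psi-\nu\Lambda^\gamma\psi)+\mathcal B_\psi(\theta,\theta)\Big)d\tau \tag{2}
$$
for all $\psi\in\mathcal T$ and $t\le T$.

It is equivalent to use only compactly supported $\psi$, because testing with $\psi(x/R)$ and letting $R\to\infty$ gives conservation of mass. For $\beta\le1$ we have $\mathcal B_\psi(\theta,\theta)=\int\theta\,v\cdot\nabla\psi$, so (2) is the usual definition. For $\beta>1$ it is the standard commutator formulation.

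We write $C^{1+\beta}$ for $C^{1,\beta}$ if $\beta\le1$, and for $C^{2,\beta-1}$ if $\beta>1$. Fix $M\ge1$ and a finite set $A\subset\mathbb R$. A function $\Theta:\mathbb R^2\to A$ is a *regular step function* if it has the following two properties.

- It vanishes outside $B(0,M)$ and is locally constant off a nonempty compact set $\Gamma$.
- Each $p\in\Gamma$ is the origin of positively oriented orthonormal coordinates in which, inside $B(p,1/M)$,
$$\Gamma=\{y_2=h(y_1)\},\qquad h(0)=h'(0)=0,\qquad \|h\|_{C^{1+\beta}}\le M.$$
In this ball $\Theta$ equals $a^+(p)$ below the graph and $a^-(p)<a^+(p)$ above it.

A *regular solution* is a weak solution $\Theta$ with $\nu=0$ that is a regular step function for every $t\in[0,T]$, with $M$ and $A$ fixed. If $A=\{0,1\}$, we call it a *regular patch*. Several components and holes are allowed.

Regular patches exist locally in time for initial boundaries in $H^2$ if $\beta\le\frac12$, in $H^3$ if $\beta\le\frac32$, and in $H^4$ for all $\beta<2$ [G, GP, CCCGW]. The Appendix checks that these contour solutions satisfy (2).

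Given a regular solution $\Theta$ and a weak solution $\theta$, put
$$
d(x,t)=\operatorname{dist}(x,\Gamma_t),\qquad \rho=\theta-\Theta,\qquad \mathcal D(t)=\int|\rho|\min(d,1)\,dx .
$$

### 1.3. New results

**Theorem 1.** *Let $0<\beta<2$ and let $\Theta=\chi_{\Omega_t}$ be a regular patch on $[0,T]$. Let $\theta$ be any weak solution of (1), with any $\nu\ge0$, such that $0\le\theta\le1$. Then*
$$
\mathcal D(t)\le Ce^{Ct}\big(\mathcal D(0)+\nu t\big)\qquad(0\le t\le T),
$$
*where $C$ depends only on $K$, $\gamma$ and $M$.*

**Corollary 2.** *In the setting of Theorem 1 the following hold.*

(a) *If $\nu=0$ and $\theta(0)=\chi_{\Omega_0}$, then $\theta(t)=\chi_{\Omega_t}$ on $[0,T]$.*

(b) *Suppose that $\theta(0)=\chi_{\Omega_0}$ outside the $\delta$-neighbourhood of $\partial\Omega_0$, and that $\delta,\nu\in[0,1]$. Then for $1\le p<\infty$ and $t\le T$,*
$$
\|\theta(t)-\chi_{\Omega_t}\|_{L^p}\le C_T\,(\delta^2+\nu t)^{1/(2p)} .
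$$

The power of $\delta$ is optimal already at $t=0$. For $\gamma=2$ the power of $\nu t$ is also optimal, as the solution $e^{\nu t\Delta}\chi_{B(0,1)}$ shows.

The condition $0\le\theta\le1$ is the maximum principle. For patch data it is equivalent, by conservation of mass, to requiring that the $L^1$ and $L^\infty$ norms never exceed their initial values. It holds for all weak limits of approximations that obey the maximum principle, such as vanishing viscosity or mollification of $K$.

For $\beta\le1$ we also treat patches of arbitrary strengths and signs. Call a weak solution an *entropy solution* if
$$
\Big[\int f(\theta)\psi\Big]_0^t\le\int_0^t\!\!\int f(\theta)\,(\partial_t\psi+v\cdot\nabla\psi-\nu\Lambda^\gamma\psi) \tag{3}
$$
for all $t$, all $0\le\psi\in\mathcal T$ and all convex Lipschitz $f$ with $f(0)=0$. Classical solutions, viscous or not, satisfy (3). So do renormalized inviscid solutions.

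**Theorem 3.** *Let $0<\beta\le1$, let $\Theta$ be any regular solution, and let $\theta$ be an entropy solution with $|\theta|\le L$. Then*
$$\mathcal D(t)\le Ce^{Ct}\big(\|\rho(0)\|_{L^1}+\nu t\big),$$
*where $C$ depends only on $K,\gamma,M,A,L$.*

**Scope.** Corollary 2(a) contains the uniqueness statements of [L] for boundaries that stay uniformly embedded. Even among patches, it lowers the Hölder threshold from $C^{1,2\beta+}$ to $C^{1,\beta}$. It does not cover general $H^2$ boundaries when $\beta>\frac12$, or general $H^3$ boundaries when $\beta>\frac32$. We make no claim about solutions that violate the stated admissibility conditions. We also do not claim that smoothed fronts remain smooth: part (b) holds for every weak continuation with values in $[0,1]$.

### 1.4. Method

The key idea of [L], where $2\alpha=\beta$, concerns the $L^2$ estimate for the difference of two patches. The dangerous term has an odd kernel, and after symmetrization that kernel is integrable along the boundary. We use this idea when the second solution has no boundary at all. The quantity $\mathcal D$ replaces the squared $L^2$ distance between two curves.

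Let $\Phi$ behave like a signed distance to $\Gamma_t$. Then $\int\rho\Phi\asymp\mathcal D$. If $u$ is the velocity of $\Theta$, then formally, for $\nu=0$,
$$
\frac d{dt}\int\rho\Phi=\int\rho\,(\partial_t+u\cdot\nabla)\Phi+\mathcal B_\Phi(\rho,\rho).
$$
The symmetrized kernel in $\mathcal B_\Phi$ vanishes identically when $\nabla^2\Phi$ is a constant multiple of the identity. We construct $\Phi$ so that it is close to such a quadratic polynomial near each boundary point. This gives the full range $\beta<2$.

Several ingredients have precedents.

- Distance-weighted relative entropies for curves and interfaces appear in [JS, FH].
- For a disc, our functional is essentially the conserved quantity used in [SV].
- Symmetrization is classical for weak formulations [Sc] and for modulated energies [Se].
- Our weight is a regularized distance in the spirit of [DFM], built from the Möbius-covariant $|x-y|^{-4}$ potential (see [OS]).

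The proofs do not rely on results from these papers.

## 2. Geometry

Let $\Theta$ be a regular solution and set $\sigma=\min(\beta,1)$. Implicit constants depend only on $K,\gamma,M,A$ and on fixed cutoff functions. In Sections 6 and 7 they may also depend on the bound $L$ for $|\theta|$. We often omit $t$.

For $p\in\Gamma$, let $n(p)$ be the unit normal pointing to the side where $\Theta=a^-(p)$. Put $\kappa(p)=-h''(0)$ if $\beta>1$, and $\kappa(p)=0$ if $\beta\le1$. Define
$$
P_p(y)=n(p)\cdot(y-p)+\tfrac12\kappa(p)|y-p|^2 .
$$
Its zero set is the tangent line or the osculating circle, and
$$
(x-y)^\perp\cdot\big(\nabla P_p(x)-\nabla P_p(y)\big)=0\quad\text{for all }x,y. \tag{4}
$$
Let $\Theta_p$ equal $a^+(p)$ on $\{P_p<0\}$ and $a^-(p)$ elsewhere. Let $N_p=\{\Theta\ne\Theta_p\}$.

The graph property gives
$$
|\{d\le r\}\cap B(x,R)|\lesssim r\min(R,1)\qquad(0<r\le1). \tag{5}
$$
Near $p$, the set $N_p$ lies between two graphs of size $O(|y_1|^{1+\sigma})$ that differ by $O(|y_1|^{1+\beta})$. Hence
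$$
|N_p\cap B(p,R)|\lesssim R^{2+\beta},\qquad |n(p)\cdot(y-p)|\lesssim|y-p|^{1+\sigma}\quad(y\in N_p). \tag{6}
$$
Both bounds are trivial at distances $\gtrsim1$, so they hold at all scales.

For $p,q\in\Gamma$, let $\xi=n(q)-\nabla P_p(q)$. We claim that
$$
|\xi|\lesssim|p-q|^\beta,\qquad |(p-q)^\perp\cdot\xi|\lesssim|p-q|^{1+\beta+\sigma}. \tag{7}
$$
It suffices to take $\ell=|p-q|$ small and to use the coordinates at $p$.

- If $\beta\le1$, then $\xi=(-h',1)/\sqrt{1+h'^2}-(0,1)$, with $|h'|\lesssim\ell^\beta$.
- If $\beta>1$, then $dn=\kappa\,dz$ along $\Gamma$. So $\xi=\int_p^q(\kappa-\kappa(p))\,dz$, where $dz=(1,h')\,dy_1$, $|h'|\lesssim \ell$ and $|\kappa-\kappa(p)|\lesssim\ell^{\beta-1}$.

In both cases $\xi=(O(\ell^\beta),O(\ell^{\beta+\sigma}))$. Since $q-p=(O(\ell),O(\ell^{1+\sigma}))$, this proves (7).

**Continuity in time.** Regular step functions are bounded in $BV$ and supported in a fixed ball. They therefore form a precompact subset of $L^1$, and the weakly continuous map $t\mapsto\Theta(t)$ is continuous in $L^1$.

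A small ball $B(p,\lambda)$ with $p\in\Gamma_t$ contains a set of measure at least $c\lambda^2$ on which $\Theta(t)=a^+(p)$, and likewise for $a^-(p)$. Suppose that $\|\Theta(t)-\Theta(t')\|_{L^1}<c\lambda^2$. Then $\Gamma_{t'}$ meets this ball and separates the same two values there. The same holds with $t$ and $t'$ exchanged.

Thus $d$ is jointly continuous, and $\Theta$ is locally constant in $(x,t)$ on $\{d>0\}$. For $d(x,t)$ small, let $p$ be a nearest point of $\Gamma_t$ and set
$$I(x,t)=[a^-(p),a^+(p)].$$
This interval is well defined and locally constant in $(x,t)$.

## 3. The weight

For $d(x)>0$ small, $\Theta(x)$ is one endpoint of $I(x)$. Let $b(x)$ be the other endpoint, and define
$$
W(x)=\frac4\pi\int\frac{\Theta(y)-\Theta(x)}{b(x)-\Theta(x)}\,\frac{dy}{|x-y|^4},\qquad \varphi(x)=\pm W(x)^{-1/2}.
$$
The sign is $+$ where $\Theta=a^-$ and $-$ where $\Theta=a^+$. Set $\varphi=0$ on $\Gamma$.

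**Lemma 4.** *There is $r_0\in(0,1)$ with the following property. Let $r=d(x)\in(0,r_0]$, and let $p\in\Gamma$ be nearest to $x$. Then on $B(x,r/2)$ we have $W>0$ and*
$$
|\nabla^k(\varphi-P_p)|\lesssim r^{1+\beta-k},\qquad k=0,1,2. \tag{8}
$$
*Moreover, on $\{0<d\le r_0\}$,*
$$
d/2\le|\varphi|\le2d,\qquad|\nabla\varphi|\lesssim1,\qquad|\nabla^2\varphi|\lesssim d^{\sigma-1}. \tag{9}
$$

*Proof.* Write $P=P_p$ and $\kappa=\kappa(p)$. We first show that, whenever $P(z)\neq0$,
$$
\frac4\pi\int_{\{y:\,P(y)P(z)<0\}}\frac{dy}{|z-y|^4}=\frac1{P(z)^2}. \tag{10}
$$
Substitute $y=z+\zeta/|\zeta|^2$, so that $|z-y|^{-4}dy=d\zeta$. The identity $|\nabla P|^2-2\kappa P=1$ gives
$$
|\zeta|^2\,\frac{P(y)}{P(z)}=\Big|\zeta+\frac{\nabla P(z)}{2P(z)}\Big|^2-\frac1{4P(z)^2}.
$$
So the domain of integration becomes a disc of radius $1/(2|P(z)|)$, which proves (10).

Now $x=p\pm rn(p)$. For $r_0$ small, both $\Theta$ and $\Theta_p$ equal $\Theta(x)$ on $B(x,r)$, and $|P|\asymp r$ on $B(x,r/2)$. For $z$ in the smaller ball, (10) gives
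$$
W(z)-P(z)^{-2}=\frac{4}{\pi(b(x)-\Theta(x))}\int_{N_p}\frac{\Theta(y)-\Theta_p(y)}{|z-y|^4}\,dy .
$$
Here $|z-y|\gtrsim r+|y-p|$. Summing over dyadic annuli, and using (6) and $\beta<2$, we get
$$|\nabla^k(W-P^{-2})|\lesssim r^{\beta-2-k}.$$
Therefore $W=P^{-2}(1+\omega)$ with $|\nabla^k\omega|\lesssim r^{\beta-k}$. For $r_0$ small we have $|\omega|\le\frac12$ and $\varphi=P(1+\omega)^{-1/2}$. This gives (8), and (9) follows after decreasing $r_0$. ∎

Let $F$ be smooth, with $F(s)=s$ near $0$ and $F'(s)=0$ for $|s|\ge r_0/4$. A *weight* is a function $\Phi(x,t)$ that equals $F(\varphi)$ on $\{d<r_0\}$ and is locally constant on $\{d>r_0/2\}$. By (9), $F(\varphi)$ is indeed locally constant on the overlap.

## 4. The symmetrized kernel

For a weight $\Phi$ and $x,y\notin\Gamma$, let
$$H(x,y)=K(x-y)\cdot(\nabla\Phi(x)-\nabla\Phi(y)).$$

**Lemma 5.** *For every $f\in L^1\cap L^\infty$,*
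$$
\iint|H(x,y)|\,|f(x)|\,|f(y)|\,dx\,dy\lesssim\|f\|_\infty\int|f|\min(d,1).
$$

*Proof.* Since $H$ is symmetric, it suffices to prove that
$$
\int_{\{d(y)\le d(x)\}}|H(x,y)|\,dy\lesssim\min(d(x),1). \tag{11}
$$
Choose $r_1\in(0,r_0/2)$ such that $\Phi=\varphi$ on $\{d\le2r_1\}$. Write $r=d(x)$ and $R=|x-y|$.

*Case $r>r_1$.* The integrand vanishes unless $y$ lies in the bounded set $\{d\le r_0/2\}$. We have $|H|\lesssim R^{-\beta}$ for $R\le r_1/2$, and $|H|\lesssim1$ otherwise. So the integral is $O(1)$.

*Case $r\le r_1$, region $R<r/2$.* Let $p$ be nearest to $x$. By (4), we may replace $\Phi$ by $\varphi-P_p$ in $H$. Then (8) gives $|H|\lesssim r^{\beta-1}R^{-\beta}$. The integral of this over $R<r/2$ is $O(r)$.

*Case $r\le r_1$, region $R\ge r/2$.* Let $q$ be nearest to $y$. Then $|y-q|\le r$ and $|p-q|\le5R$. Applying (8) at $x$ and at $y$ gives
$$
\nabla\varphi(x)-\nabla\varphi(y)=\big[\nabla P_p(x)-\nabla P_p(y)\big]-\xi-(\kappa(q)-\kappa(p))(y-q)+O(r^\beta).
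$$
The curvature term is zero if $\beta\le1$, and is $O(rR^{\beta-1})$ if $\beta>1$.

Take the scalar product with $(x-y)^\perp=(p-q)^\perp+O(r)$. By (4) and (7),
$$
\big|(x-y)^\perp\cdot(\nabla\varphi(x)-\nabla\varphi(y))\big|\lesssim R^{1+\beta+\sigma}+rR^\beta+Rr^\beta .
$$
Hence
$$
|H(x,y)|\lesssim\frac1R\Big(R^\sigma+\frac rR+\Big(\frac rR\Big)^\beta\Big).
$$
By (5), the part of $\{d\le r\}$ in a dyadic annulus of radius $R$ has measure $O(rR)$. The expression in parentheses has a bounded sum over dyadic $R$ with $r/2\le R\lesssim1$. So this region also contributes $O(r)$, and (11) follows. ∎

## 5. The weight is almost transported

For $x\notin\Gamma$, let $u(x)=\mathrm{p.v.}\int K(x-y)\Theta(y)\,dy$. Since $K$ is odd, any ball about $x$ of radius less than $d(x)$ may be removed from this integral.

**Lemma 6.** *On $\{0<d<r_0\}$, the function $\varphi$ and all its spatial derivatives are $C^1$ in $(x,t)$, and*
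$$
|(\partial_t+u\cdot\nabla)\varphi|\lesssim d .
$$

*Proof.* Fix $(x,t)$, let $r=d(x,t)$, and let $p$ be nearest to $x$. Translate and rotate so that $x=0$ and $n(p)=(0,1)$. Then $p=(0,\pm r)$.

**Step 1: a quadratic formula.** Fix a smooth radial function $w_1$ that equals $\frac4\pi|z|^{-4}$ for $|z|\ge\frac12$. Let
$$w(z)=r^{-4}w_1(z/r),\qquad V=w*\Theta,\qquad K_r=K\,\mathbf 1_{\{|z|\ge r/2\}}.$$
By the continuity in time from Section 2, $W=c_1V+c_2$ in a space-time neighbourhood of $(0,t)$. Here $c_1,c_2$ are constants and $|c_1|\lesssim1$.

Since $\Theta$ has compact support, (2) gives $\partial_tV(x')=\mathcal B_{w(\cdot-x')}(\Theta,\Theta)$. The same holds for spatial derivatives of $V$. These expressions are jointly continuous, which proves the regularity claim.

We have $u(0)=-\int K_r\Theta$ and $\nabla V(0)=-\int\Theta\nabla w$. Hence
$$
(\partial_t+u\cdot\nabla)V(0)=Q(\Theta,\Theta),\qquad Q(f,g)=\frac12\iint J(y,z)f(y)g(z)\,dy\,dz,
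$$
where $J$ is the symmetric kernel
$$
J(y,z)=K(y-z)\cdot(\nabla w(y)-\nabla w(z))+K_r(z)\cdot\nabla w(y)+K_r(y)\cdot\nabla w(z). \tag{12}
$$
Equivalently,
$$
J(y,z)=\nabla w(y)\cdot[K_r(z)-K(z-y)]+\nabla w(z)\cdot[K_r(y)-K(y-z)]. \tag{13}
$$
Since $|\varphi|=W^{-1/2}\asymp r$, it remains to prove that $|Q(\Theta,\Theta)|\lesssim r^{-2}$.

**Step 2: a kernel bound.** We claim that if $|g|\le1$ and $g$ is even in $z_1$, then, with $R=r+|y|$,
$$
\Big|\int J(y,z)g(z)\,dz\Big|\lesssim r^{-2}\Big(\frac{r+|y_2|}{R^{3+\beta}}+\frac{r^{2-\beta}}{R^4}\Big). \tag{14}
$$
By scaling we may take $r=1$.

First let $|y|\le4$. Formula (12) gives $|J|\lesssim1+|y-z|^{-\beta}$ for $|z|\le10$. Formula (13) gives $|J|\lesssim|z|^{-2-\beta}$ for $|z|\ge10$. So the integral is $O(1)$, as required.

Now let $Y=|y|\ge4$. We split the integral into three regions.

(i) *$|z-y|\le Y/2$.* By (12), $|J|\lesssim Y^{-6}|y-z|^{-\beta}$. The contribution is $O(Y^{-4-\beta})$.

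(ii) *$|z-y|>Y/2$ and $|z|>Y/2$.* Here $|K(z)-K(z-y)|\lesssim Y|z|^{-2-\beta}$. By (13),
$$|J|\lesssim Y^{-4}|z|^{-2-\beta}+Y^{-1-\beta}|z|^{-5}.$$
The contribution is again $O(Y^{-4-\beta})$.

(iii) *$|z|\le Y/2$.* The first term of (13) is $O(Y^{-5}(1+|z|)^{-1})$ and contributes $O(Y^{-4})$. Write $K=(K^1,K^2)$. By Taylor's formula, the second term equals
$$
\sum_{i,j}z_j\,\partial_iw(z)\,\partial_jK^i(y)+O\big((1+|z|)^{-3}Y^{-3-\beta}\big).
$$
The remainder contributes $O(Y^{-3-\beta})$. For $i\ne j$, the function $z_j\partial_iw$ is odd in $z_1$, so its integral against $g$ over this disc vanishes. For $i=j$, it is integrable on $\mathbb R^2$, and
$$
|\partial_1K^1(y)|=|\partial_2K^2(y)|=C|y_1y_2|\,Y^{-4-\beta}\lesssim|y_2|\,Y^{-3-\beta}.
$$
This proves (14).

**Step 3: reflection.** Let $y^*=(-y_1,y_2)$ and $f^*(y)=f(y^*)$. We have $K(z^*)=-K(z)^*$ and $\nabla w(z^*)=(\nabla w(z))^*$. Hence $J(y^*,z^*)=-J(y,z)$, and
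$$
2Q(\Theta,\Theta)=Q(\Theta,\Theta)-Q(\Theta^*,\Theta^*)=Q(\Theta-\Theta^*,\Theta+\Theta^*).
$$
The function $\Theta+\Theta^*$ is bounded and even in $z_1$, so (14) applies to it.

Since $\Theta_p^*=\Theta_p$, the function $\Theta-\Theta^*$ vanishes outside
$$N=(N_p\cup N_p^*)\cap B(0,2M+1).$$
By (6), we have $|y_2|\lesssim r+R^{1+\sigma}$ on $N$, and $|N\cap\{R\le\lambda\}|\lesssim\lambda^{2+\beta}$. Summing (14) over dyadic values of $R$ gives
$$
|Q(\Theta,\Theta)|\lesssim r^{-2}\sum_{r\le R\lesssim1}\Big(\frac rR+R^\sigma+\Big(\frac rR\Big)^{2-\beta}\Big)\lesssim r^{-2}.\qquad∎
$$

## 6. The main estimate

**Proposition 7.** *Let $\Phi$ be a weight and let $\theta$ be a weak solution with $|\theta|\le L$. Then*
$$
\Big|\Big[\int\rho\,\Phi\Big]_0^t\Big|\lesssim\int_0^t\mathcal D(\tau)\,d\tau+\nu t .
$$

*Proof.* The weight is not smooth across $\Gamma$, so we cut it off there. Let $\eta$ be smooth, with $\eta=0$ on $[-1,1]$ and $\eta=1$ outside $[-2,2]$. Let $m(s)=(s\eta(s))'$. For small $\varepsilon>0$ put
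$$
\Phi_\varepsilon=\eta(\varphi/\varepsilon)\,\Phi,\qquad m_\varepsilon=m(\varphi/\varepsilon),
$$
where $\eta(\varphi/\varepsilon)$ and $m_\varepsilon$ are extended by $1$ to $\{d\ge r_0\}$.

The function $\Phi_\varepsilon$ vanishes on $\{d<\varepsilon/2\}$, so $\Phi_\varepsilon\in\mathcal T$ by Lemma 6. Also $\Phi_\varepsilon\to\Phi$ uniformly, and
$$
\nabla_{x,t}\Phi_\varepsilon=m_\varepsilon\nabla_{x,t}\Phi,\qquad|m_\varepsilon|\lesssim1,\qquad|\nabla m_\varepsilon|\lesssim\varepsilon^{-1},\qquad m_\varepsilon=1\ \text{ on }\{d\geq4\varepsilon\}.
$$
Subtracting the identities (2) for $\theta$ and $\Theta$ gives
$$
\Big[\int\rho\Phi_\varepsilon\Big]_0^t=\int_0^t\Big(\int\rho\,\partial_t\Phi_\varepsilon+2\mathcal B_{\Phi_\varepsilon}(\rho,\Theta)+\mathcal B_{\Phi_\varepsilon}(\rho,\rho)-\nu\int\theta\,\Lambda^\gamma\Phi_\varepsilon\Big)d\tau .
$$

*Linear terms.* Since $\Phi_\varepsilon$ vanishes near $\Gamma$, we have $\Theta\nabla\Phi_\varepsilon=\nabla(\Theta\Phi_\varepsilon)$ with $\Theta\Phi_\varepsilon\in C_c^\infty$. The field $K$ is divergence free and tangent to circles about the origin. Therefore
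$$\int_{|x-y|>\lambda}K(x-y)\cdot\nabla\Phi_\varepsilon(y)\,\Theta(y)\,dy=0\qquad\text{for every }\lambda>0.$$
Letting $\lambda\to0$ for each $x\notin\Gamma$ gives $2\mathcal B_{\Phi_\varepsilon}(\rho,\Theta)=\int\rho\,u\cdot\nabla\Phi_\varepsilon$. By Lemma 6, the first two terms add up to
$$
\int\rho\,m_\varepsilon\,(\partial_t+u\cdot\nabla)\Phi=O(\mathcal D).
$$

*Quadratic term.* Write
$$
\nabla\Phi_\varepsilon(x)-\nabla\Phi_\varepsilon(y)=m_\varepsilon(x)\big(\nabla\Phi(x)-\nabla\Phi(y)\big)+\big(m_\varepsilon(x)-m_\varepsilon(y)\big)\nabla\Phi(y).
$$
The first part contributes $O(\mathcal D)$ by Lemma 5.

The second part vanishes unless $x$ or $y$ lies in $\{d\le4\varepsilon\}$, and it is $O((|x-y|/\varepsilon)^{\beta/2})$. By (5), it contributes at most
$$
C\varepsilon^{1-\beta/2}\sup_x\int\frac{|\rho(y)|\,dy}{|x-y|^{1+\beta/2}}\lesssim\varepsilon^{1-\beta/2}\|\rho\|_{L^1\cap L^\infty}.
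$$
This tends to $0$ with $\varepsilon$, uniformly in time.

*Dissipation.* By (9),
$$|\nabla^2\Phi_\varepsilon|\lesssim d^{\sigma-1}\mathbf 1_{\{d\le r_0\}}+\varepsilon^{-1}\mathbf 1_{\{d\le4\varepsilon\}}.$$
By (5), $\Phi_\varepsilon$ minus its value at infinity is therefore bounded in $W^{2,1}$, uniformly in $\varepsilon$. The operator $\Lambda^\gamma$ maps $W^{2,1}$ to $L^1$. For $\gamma<2$ this follows from its representation by second differences. So the last term is $O(\nu)$.

Letting $\varepsilon\to0$ completes the proof. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Take $F$ odd and nondecreasing. Let $\Phi=F(\varphi)$ on $\{d<r_0\}$. Elsewhere, let $\Phi=-F(r_0)$ in $\Omega_t$ and $\Phi=F(r_0)$ outside $\Omega_t$. This is a weight, and $|\Phi|\asymp\min(d,1)$ by (9).

Since $0\le\theta\le1$, we have $\rho\le0$ in $\Omega_t$ and $\rho\ge0$ outside. Thus $\rho\Phi=|\rho||\Phi|$, and $\int\rho\Phi\asymp\mathcal D$. Proposition 7 gives
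$$
\mathcal D(t)\le C\Big(\mathcal D(0)+\nu t+\int_0^t\mathcal D\Big).
$$
The function $\mathcal D$ is bounded, so Gronwall's lemma finishes the proof. ∎

### Proof of Corollary 2

Part (a) is the case $\mathcal D(0)=\nu=0$.

In part (b), (5) gives $\mathcal D(0)\lesssim\delta^2$. It also gives $\|\rho\|_{L^1}\le C\lambda+\mathcal D/\lambda$ for every $\lambda\in(0,1]$. Hence
$$\|\rho\|_{L^1}\lesssim\mathcal D^{1/2}+\mathcal D.$$
Now apply Theorem 1 and the bound $\|\rho\|_{L^p}^p\le\|\rho\|_{L^1}$. ∎

### Proof of Theorem 3

Take a smooth function $Z_0:\mathbb R\to[0,1]$ that equals $1$ for $|s|\le r_0/8$ and $0$ for $|s|\ge r_0/4$. Let $Z=Z_0(\varphi)$, extended by zero. Then $\Phi=Z\varphi$ is a weight. Define
$$
\mathcal E=\int\rho\,\Phi+\mathcal R,\qquad\mathcal R=\int\big(2Z\operatorname{dist}(\theta,I)+(1-Z)|\rho|\big).
$$

*Coercivity.* On the support of $Z$, let $\theta'$ be the point of $I$ nearest to $\theta$. Then $(\theta'-\Theta)\varphi\ge0$ and $|\varphi|\le1$. Hence
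$$
\rho\varphi+2|\theta-\theta'|\ge|\theta'-\Theta||\varphi|+|\theta-\theta'|\ge|\rho||\varphi| .
$$
Also $\operatorname{dist}(\theta,I)\le|\rho|$. It follows that $\mathcal D/2\le\mathcal E\lesssim\|\rho\|_{L^1}$.

*Evolution of $\mathcal R$.* The quantity $\mathcal R$ is a finite sum of terms $\int f(\theta)\psi$ of two types:
$$
f=2\operatorname{dist}(\cdot,[a,a']),\quad\psi=Z\,\mathbf 1_{\{I=[a,a']\}};\qquad\qquad f=|\cdot-a|,\quad\psi=(1-Z)\mathbf 1_{\{\Theta=a\}}.
$$
Each $\psi$ is nonnegative and belongs to $\mathcal T$. The derivatives $\partial_t\psi$, $\nabla\psi$ and $\nabla^2\psi$ are supported in
$$U=\{r_0/16\le d\le r_0/2\}.$$
They are bounded by (9) and Lemma 6, because $u$ is bounded on $U$. On the support of $\psi$ we have $f(\Theta)=0$, and so $f(\theta)\le2|\rho|$.

If $f(0)\ne0$, then $\psi$ has compact support, and (3) is unaffected by adding a constant to $f$. So (3) applies to every term. Since $\|\Lambda^\gamma\psi\|_{L^1}\lesssim1$, we obtain
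$$
\mathcal R(t)-\mathcal R(0)\le C\int_0^t\!\!\int_U|\rho|\,(1+|v|)+C\nu t .
$$

Let $\rho'=\rho\,\mathbf 1_{\{d\ge r_0/32\}}$. Then $\|\rho'\|_{L^1}+\|\rho'\|_{L^2}^2\lesssim\mathcal D$. The field
$$v-K*\rho'=u+K*(\rho-\rho')$$
is bounded on $U$.

Convolution with $K\mathbf 1_{\{|z|<1\}}$ is bounded on $L^2$. Indeed, this kernel is integrable for $\beta<1$ and is a truncated Riesz kernel for $\beta=1$. The rest of $K$ is bounded. Since $\int_U|\rho|\lesssim1$, we conclude that
$$
\int_U|\rho|(1+|v|)\lesssim\|\rho'\|_{L^1}+\|\rho'\|_{L^2}^2\lesssim\mathcal D .
$$
Together with Proposition 7, this gives
$$\mathcal E(t)\le\mathcal E(0)+C\int_0^t\mathcal D+C\nu t.$$
Coercivity and Gronwall's lemma finish the proof. ∎

## Appendix. Contour solutions are weak solutions

Write $K=\nabla^\perp G$ with $G(z)=-c_\beta\beta^{-1}|z|^{-\beta}$. The contour equation says that $\partial\Omega_t$ moves with normal velocity
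$$
V_n(p)=-\int_{\partial\Omega_t}G(p-q)\;n(q)^\perp\!\cdot n(p)\,ds(q).
$$
For a $C^{1+\beta}$ boundary the integrand is $O(|p-q|^{\sigma-\beta})$, which is integrable.

Replace $|z|^2$ by $|z|^2+\lambda^2$ in $G$, and denote the resulting objects by $K^{(\lambda)}$, $V_n^{(\lambda)}$ and $\mathcal B^{(\lambda)}$. Two applications of the divergence theorem give
$$
\mathcal B_\psi^{(\lambda)}(\chi_\Omega,\chi_\Omega)=\int_\Omega(K^{(\lambda)}*\chi_\Omega)\cdot\nabla\psi=\int_{\partial\Omega}\psi\,V_n^{(\lambda)}\,ds .
$$
Let $\lambda\to0$. By dominated convergence, for time-independent $\psi$,
$$\mathcal B_\psi(\chi_{\Omega_t},\chi_{\Omega_t})=\int_{\partial\Omega_t}\psi\, V_n\,ds=\frac d{dt}\int_{\Omega_t}\psi .$$
This gives (2) with $\nu=0$.
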